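\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title{Pure Point Spectrum and Asymptotic Completeness\\ of the Hubbard Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hamiltonian of $N$ electrons on $\mathbb{Z}$, with nearest-neighbor hopping and an on-site interaction of strength $U\neq 0$, is shown to be asymptotically complete for all $N$ and all $U$. For $N\geq 3$ and every total quasi-momentum $K$, the singular continuous spectrum is empty and the pure point spectrum, embedded eigenvalues included, is found exactly. It is empty for odd $N$. For even $N$ it consists of one simple, explicit eigenvalue, which is missing at one value of $K$. All other states break up into single electrons and such bound states. Thus Takahashi's string hypothesis is exact for finitely many electrons on the infinite chain. The only input from the theory of integrable systems is the commutativity of Shastry's transfer matrices. It forces generalized eigenfunctions to satisfy a linear recurrence in each distance between neighboring particles, and this takes the place of propagation estimates and of contour integrals.\\[0.9ex]
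\textit{Key words.} $N$-body lattice Schr\"odinger operators; embedded eigenvalues; asymptotic completeness; Hubbard model.\\[0.5ex]
\textit{2020 Mathematics Subject Classification.} 81U10; 81Q10; 82B23.
\end{abstract}

\section{Introduction}

Let $\Gamma\doteq\mathbb{Z}$, with dual group $\Gamma^{\ast}\doteq\mathbb{R}/2\pi\mathbb{Z}$. By a \textit{wave function} of $n$ electrons we mean any map $u:\Gamma^{n}\to(\C^{2})^{\otimes n}$ that changes sign when the positions and spins of two electrons are exchanged. Let $T_{j}$ be the shift that replaces the argument $x_{j}$ by $x_{j}+1$, and let $T\doteq T_{1}\cdots T_{n}$. For a real number $U\neq0$, the Hubbard Hamiltonian is
\begin{equation*}
H_{n}\ \doteq\ \sum_{j=1}^{n}\big(T_{j}+T_{j}^{-1}\big)+U\sum_{i<j}\delta_{x_{i},x_{j}}\ .
\end{equation*}
This is the $n$-body lattice Schr\"odinger operator with dispersion $\mathfrak{e}(p)=2\cos p$ and a zero-range pair potential. Conjugation with $(-1)^{x_{1}+\dots+x_{n}}$ reverses the sign of the hopping.

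A wave function is determined by its values on the \textit{chamber} $x_{1}\leq\dots\leq x_{n}$, where we call $g_{j}\doteq x_{j+1}-x_{j}$ the \textit{gaps}. For $K\in\Gamma^{\ast}$, let $\cH_{n}(K)$ be the Hilbert space of wave functions with
\begin{equation*}
Tu=\e^{iK}u\ ,\qquad \|u\|^{2}\doteq\frac{1}{n!}\sum_{x\in\Gamma^{n}/\Gamma}|u(x)|^{2}<\infty\ ,
\end{equation*}
where $\Gamma$ acts diagonally. The restriction $H_{n}(K)$ of $H_{n}$ to this space is bounded and self-adjoint. We write $N_{\mathrm{pp}}[n,K]$ for the number of its eigenvalues, counted with multiplicity. The case $(n,K)=(2,\pi)$ is degenerate, because $H_{2}(\pi)=U\delta_{x_{1},x_{2}}$.

The purpose of this paper is to find the pure point spectrum and the long-time behavior of $H_{N}(K)$ in all other cases. To state the answer, we first list the stable clusters. For one electron set $I_{1}\doteq\Gamma^{\ast}$, $E_{1}(k)\doteq2\cos k$ and $\varphi_{1,k}(x)\doteq\e^{ikx}$. For $m\geq1$ set $I_{2m}\doteq\{k\in\Gamma^{\ast}\,|\,\e^{ik}\neq(-1)^{m}\}$ and
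\begin{equation}
E_{2m}(k)\ \doteq\ \mathrm{sgn}(U)\sqrt{m^{2}U^{2}+8\big(1-(-1)^{m}\cos k\big)}\ . \label{energy}
\end{equation}
For $k\in I_{2m}$ there is exactly one number $a=\rho\,\e^{i\theta}$, $\rho>1$, such that
\begin{equation}
\e^{2i\theta}=(-1)^{m-1}\e^{ik}\ ,\qquad 2(\rho-\rho^{-1})\cos\theta=mU\ . \label{def.a}
\end{equation}
With $\sigma(z)\doteq z-z^{-1}$, define $q_{l}:\mathbb{Z}\to\C$ by $q_{l}(0)=0$, $q_{l}(1)=1$ and
\begin{equation*}
q_{l}(g+1)-q_{l}(g-1)=\big(\sigma(a)-lU\big)\,q_{l}(g)\ .
\end{equation*}
Let $\mathsf{s}\in\C^{2}\otimes\C^{2}$ be the spin singlet. On the chamber, set
\begin{equation}
\varphi_{2m,k}(x)\ \doteq\ C\,a^{x_{1}}\,\bar{a}^{-x_{2m}}\prod_{l=1}^{m-1}(-1)^{x_{2l}}\,q_{l}(x_{2l+1}-x_{2l})\ \mathsf{s}^{\otimes m}\ . \label{string}
\end{equation}
For a suitable $C>0$ this is a normalized eigenvector of $H_{2m}(k)$ with eigenvalue $E_{2m}(k)$ (Lemma~\ref{strings}). It is known as the $k$-$\Lambda$ string of length $2m$.

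A \textit{composition} $\alpha=(n_{1},\dots,n_{r})$ of $N$ divides $\{1,\dots,N\}$ into consecutive blocks of sizes $n_{1},\dots,n_{r}$. Let $\mathbb{T}_{\alpha}\doteq\{k\in(\Gamma^{\ast})^{r}\,|\,k_{1}+\dots+k_{r}=K\}$, with normalized Haar measure $\dd k$. We call $\alpha$ a \textit{channel} if each $n_{i}$ is even or equal to one. In this case let $\cK_{\alpha}$ be the space of square-integrable functions on $\{k\in\mathbb{T}_{\alpha}\,|\,k_{i}\in I_{n_{i}}\text{ for all }i\}$ with values in the spin space of the single electrons. Put
\begin{equation*}
E_{\alpha}(k)\doteq\sum_{i}E_{n_{i}}(k_{i})\ ,\qquad\varphi_{\alpha,k}\doteq\bigotimes_{i}\varphi_{n_{i},k_{i}}\ ,
\end{equation*}
and define a contraction $J_{\alpha}:\cK_{\alpha}\to\cH_{N}(K)$ by
\begin{equation}
[J_{\alpha}\phi](x)\ \doteq\ \int_{\mathbb{T}_{\alpha}}\varphi_{\alpha,k}(x)\,\phi(k)\,\dd k \label{def.J}
\end{equation}
at the points of the chamber where all gaps between blocks are positive, and by zero at its other points. The cluster velocities are $v_{i}\doteq E_{n_{i}}^{\prime}(k_{i})$. Let $\cK_{\alpha}^{\pm}\subset\cK_{\alpha}$ consist of the functions supported in $\{\pm v_{1}<\dots<\pm v_{r}\}$. The wave operators are
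\begin{equation}
\Omega_{\alpha}^{\pm}\ \doteq\ \operatorname*{s-lim}_{t\to\pm\infty}\ \e^{itH_{N}(K)}J_{\alpha}\,\e^{-itE_{\alpha}}\ . \label{def.Omega}
\end{equation}

Our main result, Theorem~\ref{th.main}, states that for all $U\neq0$ and $(N,K)\neq(2,\pi)$ the operators
\begin{equation}
\bigoplus_{\alpha}\Omega_{\alpha}^{\pm}:\ \bigoplus_{\alpha}\cK_{\alpha}^{\pm}\ \longrightarrow\ \cH_{N}(K)\qquad\text{are unitary.} \label{main}
\end{equation}
In particular $H_{N}(K)$ has no singular continuous spectrum and, for $N\geq2$,
\begin{equation}
N_{\mathrm{pp}}[N,K]=\begin{cases}1&\text{if $N$ is even and $K\in I_{N}$,}\\ 0&\text{otherwise.}\end{cases} \label{main.Npp}
\end{equation}
For even $N\geq4$ and small $|U|$, the eigenvalue $E_{N}(K)$ lies inside the continuum of $N$ free electrons. So (\ref{main.Npp}) is also a statement about embedded eigenvalues.

Bach, de Siqueira Pedra and Lakaev \cite{BPL} studied the size of the pure point spectrum for one particle with a general dispersion. They were motivated in part by many-body Hamiltonians at fixed quasi-momentum and by scattering theory. Recent sharp results on embedded eigenvalues for one particle are in \cite{GL}. For $N\geq3$ the interaction does not decay in the relative coordinates, and one-body methods do not apply.

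In the continuum, $N$-body asymptotic completeness is a theorem of Sigal and Soffer \cite{SS}; see also \cite{Graf}. These proofs use the free motion of centers of mass, which has no counterpart on a lattice. Graf and Schenker \cite{GS} proved completeness for two magnons, and Dybalski \cite{Dy} describes the lattice problem as open beyond two bodies. For a continuum three-body model with non-quadratic dispersion see \cite{BS}. The completeness theorems for all $N$ closest to ours concern models solved by a scalar Bethe ansatz: the Heisenberg chains \cite{BT,BG}, related particle systems \cite{BCPS}, and the Bose gas with point interaction \cite{HO}. They rest on explicit Plancherel formulas.

The Hubbard chain requires the nested Bethe ansatz of Lieb and Wu \cite{LW}. Takahashi \cite{Ta} postulated that its only bound states of electrons are the $k$-$\Lambda$ strings. The counting of states in \cite{EKS} assumes this hypothesis, and Murakami and G\"ohmann \cite{MG} constructed the string states on the infinite chain. See \cite{Book} for an overview. Hence the functions (\ref{string}) are not new. What we prove is that there are no other bound states, and that these generate all scattering states. We know of no earlier proof of either fact for general $N$. Our results concern finitely many electrons on the infinite chain; we claim nothing about finite rings or positive density.

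The proof never constructs the $N$-body scattering eigenfunctions. We diagonalize $H_{N}(K)$ together with Shastry's transfer matrix \cite{Sh1,Sh2}. A joint eigenvalue is encoded by a polynomial $P$ of degree at most $N$, and dividing the electrons into distant groups factorizes $P$. There are only finitely many factorizations, so a joint eigenfunction is an exponential polynomial in each large gap. Bessel's inequality then shows that the momenta of the non-decaying terms have absolutely continuous distributions, and the Riemann--Lebesgue lemma gives (\ref{main}). This use of \textit{constant terms} is adapted from harmonic analysis on $p$-adic groups and spherical varieties \cite{Be,SV}. The classification of bound states by an extremal ordering of the roots of $P$ is in the spirit of \cite{Ze}.

The paper has the following structure:
\begin{itemize}
\item Section~\ref{sec.general} introduces the transfer matrix on the infinite chain and describes its joint eigenvalues.
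\item Section~\ref{sec.eigen} constructs the constant terms and finds all square-summable joint eigenfunctions (Theorem~\ref{th.bound}).
\item Section~\ref{sec.main} contains the statement and proof of Theorem~\ref{th.main}.
\item The Appendix (Section~\ref{Appendix}) collects the explicit computations.
\end{itemize}

\section{The Conserved Quantities of $H_{n}$ -- General Facts}\label{sec.general}

A \textit{configuration} is a pair $c=(A,B)$ of subsets of $\Gamma$ with $|A|+|B|=n$. Let $u(c)$ be the component of $u$ in which the points of $A$, in increasing order and with spin up, are followed by those of $B$, in increasing order and with spin down. These are orthonormal coordinates, and
\begin{equation}
[H_{n}u](c)=\sum_{c^{\prime}\sim c}u(c^{\prime})+U\,|A\cap B|\,u(c)\ . \label{H.conf}
\end{equation}
Here $c^{\prime}\sim c$ means that one electron is moved by one step, to a site not occupied by the same spin. We call an operator \textit{local} if it commutes with $T$, has bounded matrix elements and moves the electrons by a bounded distance. Local operators act on all wave functions, and are bounded on each $\cH_{n}(K)$.

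\begin{lemma}[Eigenfunctions with Bounded Gaps]\label{compact}
Let $n\geq2$ and let $u\neq0$ satisfy $Tu=\zeta u$ and $H_{n}u=Eu$, with $\zeta,E\in\C$. If the gaps are bounded on the support of $u$, then $n=2$ and $\zeta=-1$.
\end{lemma}

The proof is in Appendix~\ref{proof.compact}. Next, define $\kappa=\kappa(\lambda)$ near $\lambda=0$ by
\begin{equation*}
\sinh2\kappa=\tfrac{U}{4}\sin2\lambda\ ,\qquad\kappa(0)=0\ .
\end{equation*}
A \textit{diagram} from $c$ to $c^{\prime}$ assigns an occupation number $0$ or $1$ to each bond and each spin. For each site and spin we require that the occupation in $c$ plus that of the left bond equal the occupation in $c^{\prime}$ plus that of the right bond. The \textit{weight} of a diagram is the product of the following factors. Each site and spin contributes
\begin{itemize}
\item $1$ if the four occupation numbers are equal,
\item $\tan\lambda$ if the two bonds have one value and the site has the other value in both $c$ and $c^{\prime}$,
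\item $1/\cos\lambda$ in the remaining cases.
\end{itemize}
In addition, each bond occupied by exactly one spin contributes $\e^{-2\kappa}$.

We use the following theorem of Shastry \cite{Sh1,Sh2}; see also \cite{MR} and \cite[Chapter 12]{Book}: \textit{On a finite ring, the matrices whose $(c,c^{\prime})$ entry is the sum of the weights of all diagrams from $c$ to $c^{\prime}$ commute for different values of $\lambda$.} Up to a scalar, these are his transfer matrices: two free-fermion six-vertex models with weights $(\cos\lambda,\sin\lambda,1)$, coupled on the horizontal bonds.

On $\Gamma$ we require distant bonds to be empty. There is then at most one diagram from $c$ to $c^{\prime}$. In it each electron moves to the right by some $d_{i}\geq0$, and its weight is $\mathcal{O}(\lambda^{\sum|d_{i}-1|})$. The weights therefore define a formal series $\tau(\lambda)=\sum_{m\geq0}\tau_{m}\lambda^{m}$ of local operators. On a long ring, a diagram with a line winding around the ring has high order in $\lambda$. So, to any fixed order, the matrices on the ring agree with $\tau$ on configurations in a short arc. Hence \textit{the $\tau_{m}$ commute}.

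We need three more properties, all read off from the weights. First,
\begin{equation}
\tau_{0}=T\ ,\qquad\tau_{1}=T\big(H_{n}-\tfrac{U}{2}n\big)\ . \label{tau1}
\end{equation}
Indeed, a single $d_{i}\in\{0,2\}$ gives the hopping in (\ref{H.conf}), and the bond factors give $-\frac{U}{2}(n-2|A\cap B|)$.

Second, $\tau$ \textit{factorizes}. Regard $u$ as a function of two groups, the first $j$ electrons and the remaining ones. Where $g_{j}>m+2$, the operator $\tau_{m}$ acts as the coefficient of $\lambda^{m}$ in $\tau\otimes\tau$, and likewise for $\tau_{m}^{\ast}$. The sign relating $u(c)$ to the two-group amplitude plays no role, since it depends only on the numbers of up and down spins in each group.

Third, for $n=1$ a geometric series gives $\tau(\lambda)=\Lambda(\lambda,T)$, where
\begin{equation}
\Lambda(\lambda,z)\ \doteq\ \frac{\tan\lambda+\e^{-2\kappa}z}{1-\e^{-2\kappa}z\tan\lambda}\ =\ -\cot\lambda\ \frac{y_{1}-z}{y_{2}-z} \label{Lambda}
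\end{equation}
with $y_{1}\doteq-\e^{2\kappa}\tan\lambda$ and $y_{2}\doteq\e^{2\kappa}\cot\lambda$. One checks that
\begin{equation}
\sigma(y_{2})=\sigma(y_{1})+U\ ,\qquad\Lambda(\lambda,z^{-1})\,\Lambda(-\lambda,z)=1\ . \label{curve}
\end{equation}

Let $\cA_{n}$ be the algebra generated by $T^{-1}$ and all $\tau_{m}$, acting on $n$ electrons. It is commutative and contains $H_{n}$.

\begin{lemma}[Relations in $\cA_{n}$]\label{relations}
\ \begin{enumerate}
\item[(i)] $\tau(\lambda)^{\ast}\tau(-\lambda)=1$, the adjoint being taken in each coefficient. In particular, $\cA_{n}$ is a $\ast$-algebra.
\item[(ii)] Every polynomial relation satisfied, identically in $z_{1},\dots,z_{n}$, by the coefficients of $\prod_{j=1}^{n}\Lambda(\lambda,z_{j})$ and $(z_{1}\cdots z_{n})^{-1}$ is also satisfied by the $\tau_{m}$ and $T^{-1}$.
\end{enumerate}
\end{lemma}

\pf For $n=1$ use (\ref{Lambda}) and (\ref{curve}). Let $n\geq2$, and assume both claims for fewer electrons. In either case we must show that a certain local operator $G$, which commutes with $H_{n}$, is zero. The relation in question holds for $\tau\otimes\tau$ in $\cA_{j}\otimes\cA_{n-j}$. For (ii) this is because that algebra is, by induction, a quotient of an algebra of Laurent polynomials in $z_{1},\dots,z_{n}$ in which the relation holds. By factorization, $Gu$ therefore vanishes wherever one gap exceeds a fixed number. So $G\cH_{n}(K)$ is a finite-dimensional $H_{n}$-invariant space of functions with bounded gaps. By Lemma~\ref{compact} it is trivial for all $K\neq\pi$. Hence $G=0$.\epf

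We identify a character of $\cA_{n}$ with the formal series $\xi(\lambda)$ that it assigns to $\tau(\lambda)$.

\begin{lemma}[Characters of $\cA_{n}$]\label{characters}
For each character $\xi$ of $\cA_{n}$ there is a polynomial $P\neq0$ of degree at most $n$, unique up to a constant factor, with
\begin{equation}
\xi(\lambda)\,P(y_{2})=(-\cot\lambda)^{n}P(y_{1})\ . \label{Baxter}
\end{equation}
It vanishes at $0$ to the order $n-\deg P$.
\end{lemma}

\pf Comparing powers of $\lambda$ turns (\ref{Baxter}) into a linear system for the $n+1$ coefficients of $P$. Its minors of size $n+1$ are polynomials in the coefficients of $\xi$. They vanish for $\xi=\prod_{j}\Lambda(\lambda,z_{j})$, since then $P=\prod_{j}(y-z_{j})$ is a solution. By Lemma~\ref{relations}(ii) they vanish in $\cA_{n}$, and $P$ exists.

The quotient $R$ of two solutions satisfies $R(y_{1})=R(y_{2})$. The curve $\sigma(y_{2})=\sigma(y_{1})+U$ is irreducible, being the fiber product of two double covers of the line with disjoint branch sets. So the identity holds on the whole curve. As the curve is invariant under $y_{1}\mapsto-1/y_{1}$, we get $R=R_{0}\circ\sigma$ with $R_{0}$ rational and $U$-periodic. Hence $R$ is constant. The last claim follows from $\xi(0)\neq0$, $y_{1}\sim-\lambda$ and $y_{2}\sim\lambda^{-1}$.\epf

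If $P$ has $n$ nonzero roots $z_{j}$, then $T$ and $H_{n}$ take the values $\prod_{j}z_{j}$ and $\sum_{j}(z_{j}+z_{j}^{-1})$. For $n=2$ the only other possibility is $P=y$. We denote this character by $\eta$. It is the constant series $-1$, and it is the only character of $\cA_{2}$ with $T=-1$ and $H_{2}=U$. Its eigenfunctions are supported on $x_{1}=x_{2}$; they are Yang's $\eta$-pairs \cite{Ya}.

\section{Joint Eigenfunctions}\label{sec.eigen}

Fix a character $\xi$ of $\cA_{n}$, with polynomial $P$. For a composition $\alpha=(n_{1},\dots,n_{r})$ of $n$, let $\cE_{\alpha}(\xi)$ be the space of maps $\Gamma^{n}\to(\C^{2})^{\otimes n}$ that are antisymmetric within each block and on which $\tau\otimes\dots\otimes\tau$ acts as $\xi$. No growth condition is imposed. The algebra $\cA_{\alpha}\doteq\cA_{n_{1}}\otimes\dots\otimes\cA_{n_{r}}$ acts on $\cE_{\alpha}(\xi)$. If $\beta$ refines $\alpha$, then $\cA_{\alpha}$ also acts on $\cE_{\beta}(\xi)$, by factorization.

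\begin{lemma}[Constant Terms]\label{constant}
The spaces $\cE_{\alpha}(\xi)$ are finite-dimensional. There is a number $g_{\ast}$, depending on $\xi$, with the following property. If $\beta$ refines $\alpha$ and $f\in\cE_{\alpha}(\xi)$, then exactly one $f_{\beta}\in\cE_{\beta}(\xi)$ agrees with $f$ wherever each block of $\alpha$ is ordered and the gaps at the new cuts exceed $g_{\ast}$. The map $f\mapsto f_{\beta}$ commutes with $\cA_{\alpha}$ and is compatible with further refinement.
\end{lemma}

\pf For any composition $\beta$, let $\mathcal{I}_{\beta}\subset\cA_{\beta}$ be the ideal generated by the coefficients of $\tau\otimes\dots\otimes\tau-\xi$. By the uniqueness in Lemma~\ref{characters}, a character of $\cA_{\beta}/\mathcal{I}_{\beta}$ is determined by a factorization $P=P_{1}P_{2}\cdots$. So there are only finitely many. In a commutative $\C$-algebra of countable dimension, an element annihilated by all characters is nilpotent \cite{Am}. Hence, if $S$ is the translation of one block of $\beta$, there is a polynomial $p\neq0$ with $p(S)\in\mathcal{I}_{\beta}$. Since $S$ is invertible, we may assume $p(0)\neq0$. In particular, each element of $\cE_{\beta}(\xi)$ satisfies a linear recurrence in the position of each block, solvable in both directions. This proves the uniqueness of $f_{\beta}$.

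Now let $\beta$ arise from $\alpha$ by one cut, and let $S$ translate the left part of the block that was cut. The relation $p(S)\in\mathcal{I}_{\beta}$ involves finitely many local operators. By factorization, it gives $p(S)f=0$ wherever the new gap exceeds a fixed number. Thus $f$ satisfies a recurrence in each block position and in each large internal gap, and is determined by finitely many values.

Define $f_{\beta}$ by continuing the solution of $p(S)f=0$ from large values of the new gap to all values. Each coefficient of $(\tau\otimes\dots\otimes\tau-\xi)f_{\beta}$ solves the same recurrence and vanishes for large gap, so it vanishes identically. Hence $f_{\beta}\in\cE_{\beta}(\xi)$. The same reasoning gives $(Af)_{\beta}=Af_{\beta}$ for $A\in\cA_{\alpha}$. Several cuts are made one after the other.\epf

The proof shows the following. Let $u\in\cE_{(n)}(\xi)$, and fix $x_{n}$ and all gaps except $g=g_{j}$. Then $u$ lies in a fixed finite-dimensional space of sequences in $g$, spanned by finitely supported sequences and by sequences
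\begin{equation}
g^{\nu}w^{-g}\ , \label{exp.poly}
\end{equation}
where $w$ is an eigenvalue of $T_{1}\cdots T_{j}$ on $\cE_{(j,n-j)}(\xi)$.

We say that a character of $\cA_{\beta}$ \textit{occurs} in $f$ if $f_{\beta}$ has a nonzero component in the corresponding generalized eigenspace. In that case $\cA_{\beta}f_{\beta}$ contains a true eigenvector for this character, and every character occurring in that eigenvector occurs in $f$. The characters obtained by merging adjacent blocks occur in $f$ as well.

For functions on $\Gamma^{n}$, let $s_{j}$ exchange the arguments $x_{j}$ and $x_{j+1}$ without acting on the spins. Let $\Pi_{j}$ project onto the singlet in the spins $j$ and $j+1$. Set
\begin{equation*}
D_{j}\ \doteq\ \sigma(T_{j})-\sigma(T_{j+1})\ =\ (T_{j}-T_{j+1})\big(1+T_{j}^{-1}T_{j+1}^{-1}\big)\ ,
\end{equation*}
and consider the wall conditions
\begin{equation*}
(\mathbf{W}_{j})\qquad(1+s_{j})(U-D_{j}\Pi_{j})F=0\ .
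\end{equation*}
The next four lemmas are proved in Appendices~\ref{proof.Bethe}--\ref{proof.eta}. The first is the basic computation of the Bethe ansatz \cite{LW}.

\begin{lemma}\label{Bethe}
If $F:\Gamma^{n}\to(\C^{2})^{\otimes n}$ satisfies $(\mathbf{W}_{j})$ for all $j$, then there is a wave function $\widetilde{F}$ equal to $F$ on the chamber. On the chamber, $H_{n}\widetilde{F}=\sum_{j}(T_{j}+T_{j}^{-1})F$.
\end{lemma}

\begin{lemma}\label{strings}
For $k\in I_{2m}$, (\ref{string}) defines an eigenvector of $H_{2m}(k)$ with eigenvalue $E_{2m}(k)$. It is smooth in $k$. At $x_{2m}=0$, it and its $k$-derivatives decay exponentially in the gaps, locally uniformly in $k$.
\end{lemma}

\begin{lemma}\label{wall}
Let $\{j,j+1\}$ be a block of $\alpha$, and let $\beta$ arise by cutting it. Let $f\in\cE_{\alpha}(\xi)$ be a generalized eigenvector of $\cA_{\alpha}$ whose character on this block is not $\eta$. Then $f=f_{\beta}$ for $x_{j}\leq x_{j+1}$, and $f_{\beta}$ satisfies $(\mathbf{W}_{j})$.
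\end{lemma}

\begin{lemma}\label{eta}
Let $n=3$ and $P=y(y-z)$. If $f\in\cE_{(3)}(\xi)$ and $f_{(2,1)}=0$, then $f=0$.
\end{lemma}

\begin{corollary}[Bethe Form of Joint Eigenfunctions]\label{Bethe.form}
Assume that $P$ has $n$ nonzero roots, and let $u\in\cE_{(n)}(\xi)$. Then $F\doteq u_{(1,\dots,1)}$ satisfies all conditions $(\mathbf{W}_{j})$, and $u=\widetilde{F}$.
\end{corollary}

\pf The character $\eta$ cannot appear, as its polynomial does not divide $P$. By Lemma~\ref{wall}, applied to compositions with a single block of size two, $f_{(1,\dots,1)}$ satisfies $(\mathbf{W}_{j})$ whenever $f\in\cE_{\alpha}(\xi)$ and $j,j+1$ lie in one block of $\alpha$. Apply Lemma~\ref{Bethe} to $f_{(1,\dots,1)}$ in each block, and call the result $\widehat{f}$. We show that $f=\widehat{f}$, by descending induction on the number of blocks.

If all blocks have size at most two, this follows from Lemma~\ref{wall}. Otherwise, the map $f\mapsto f-\widehat{f}$ commutes with the translation and the Hamiltonian of a block of size at least three. By the induction hypothesis, its range consists of functions with bounded internal gaps. A nonzero range would contain a common eigenvector of these two operators, contrary to Lemma~\ref{compact}.\epf

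\begin{theorem}[Square-Summable Joint Eigenfunctions]\label{th.bound}
Let $n\geq2$ and $(n,K)\neq(2,\pi)$. If $u\in\cH_{n}(K)$ is a joint eigenvector of $\cA_{n}$, then $n$ is even, $K\in I_{n}$, and $u$ is a multiple of $\varphi_{n,K}$.
\end{theorem}

\pf Let $\xi$ be the character of $u$, and $P$ its polynomial.

\textit{Step 1: $P$ has $n$ nonzero roots.} Call a character of $\cA_{\alpha}$ elementary if each block either has size one or has size two and character $\eta$. Choose $\alpha$ with the largest number of blocks such that $u_{\alpha}\neq0$, and choose a joint eigenvector in $\cA_{\alpha}u_{\alpha}$. Its further constant terms vanish, so its internal gaps are bounded. By Lemmas~\ref{compact} and \ref{wall} its character is elementary.

Suppose that an elementary character containing $\eta$ occurs in $u$, and that the first $\eta$ is preceded by a single electron with root $z$. Merge these two blocks and pass to a true eigenvector. By Lemma~\ref{eta}, its constant term for the cut $(2,1)$ of the merged block is nonzero. The only factorization of $y(y-z)$ compatible with this cut is $y\cdot(y-z)$. So the elementary character with the two blocks exchanged also occurs. Repeating this, we find one that begins with $\eta$. Then $n>2$, since $(n,K)\neq(2,\pi)$, and $u$ contains a term (\ref{exp.poly}) in $g_{2}$ with $w=-1$. This contradicts $u\in\cH_{n}(K)$. So an elementary character without $\eta$ occurs, which proves the claim.

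\textit{Step 2: words.} By Corollary~\ref{Bethe.form}, $u=\widetilde{F}$ with $F$ satisfying all $(\mathbf{W}_{j})$. Decompose $F=\sum_{w}F_{w}$ into generalized eigenvectors of $T_{1},\dots,T_{n}$. Here $w=(w_{1},\dots,w_{n})$ runs over the orderings of the roots of $P$, and we call $w$ a word of $F$ if $F_{w}\neq0$. Since $u$ is square-summable and $|w_{1}\cdots w_{n}|=1$, every word satisfies
\begin{equation}
|w_{j+1}\cdots w_{n}|<1\qquad(1\leq j<n)\ . \label{decay}
\end{equation}
By Lemma~\ref{relations}(i), $\bar{\xi}(\lambda)\xi(-\lambda)=1$. With (\ref{curve}) and the uniqueness of $P$, this shows that the set of roots is invariant under $z\mapsto1/\bar{z}$. Let $a$ be a root of largest modulus. Then $|a|>1$, and all roots have modulus at least $1/|a|$.

Choose a word with the letter $a$ in the largest possible position, say $\nu+1$. Let $F^{\prime}$ be the sum of the $F_{w}$ over all words that agree with it in the first $\nu$ places. Then $F^{\prime}\neq0$ satisfies $(\mathbf{W}_{j})$ for $j>\nu$. Each word of $F^{\prime}$ has the letter $a$ in position $\nu+1$ and in no later position. We treat the first $\nu$ variables as parameters and renumber the others from $1$ to $n^{\prime}\doteq n-\nu$.

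\textit{Step 3: the structure of $F^{\prime}$.} We claim that, for $1\leq j<n^{\prime}$,
\begin{align}
&\Pi_{j}F^{\prime}=F^{\prime}\ ,\quad D_{j}F^{\prime}=UF^{\prime}&&\text{if $j$ is odd,} \label{odd}\\
&s_{j}F^{\prime}=-F^{\prime}\ ,\quad D_{j}F^{\prime}=0\ ,\quad T_{j}T_{j+1}F^{\prime}=-F^{\prime}&&\text{if $j$ is even.} \label{even}
\end{align}
We use twice the following remark:
\begin{equation}
s_{j}G=-G\ \text{ and }\ T_{j}G=T_{j+1}G\quad\Longrightarrow\quad G=0\ . \label{remark}
\end{equation}
Indeed, the second condition says that $G$ depends on $x_{j}$ and $x_{j+1}$ only through their sum.

Put $G_{j}\doteq(U-D_{j}\Pi_{j})F^{\prime}$, so that $s_{j}G_{j}=-G_{j}$. Condition (\ref{odd}) is equivalent to $G_{j}=0$. For $j=1$, the words of $G_{1}$ have $a$ in the first position and those of $s_{1}G_{1}$ do not. Hence $G_{1}=0$.

Let $j$ be even and assume (\ref{odd}) for $j-1$. Since $s_{j}D_{j}=-D_{j}s_{j}$, condition $(\mathbf{W}_{j})$ reads
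\begin{equation*}
U(1+s_{j})F^{\prime}=D_{j}\Pi_{j}(1-s_{j})F^{\prime}\ .
\end{equation*}
The left side takes values in $\mathrm{Ran}\,\Pi_{j-1}$, and the right side in $\mathrm{Ran}\,\Pi_{j}$. Because $\Pi_{j-1}\Pi_{j}\Pi_{j-1}=\frac14\Pi_{j-1}$, these spaces intersect trivially and $\Pi_{j}$ is injective on the first one. So $s_{j}F^{\prime}=-F^{\prime}$ and $D_{j}F^{\prime}=0$. Applying (\ref{remark}) to $(1+T_{j}^{-1}T_{j+1}^{-1})F^{\prime}$ gives the rest of (\ref{even}).

Let $j\geq3$ be odd and assume (\ref{even}) for $j-1$. Then $T_{j-1}T_{j}G_{j}=-G_{j}$. Applying $s_{j}$ gives $T_{j-1}T_{j+1}G_{j}=-G_{j}$. So $T_{j}G_{j}=T_{j+1}G_{j}$, and $G_{j}=0$ by (\ref{remark}). This proves the claim.

\textit{Step 4: conclusion.} By (\ref{even}), the product of the last $n^{\prime}$ letters of a word of $F^{\prime}$ is $\pm a$ if $n^{\prime}$ is odd. If $n^{\prime}$ is even it is $\pm ab$, where $b$ is the last letter. In both cases its modulus is at least one. By (\ref{decay}) we must have $\nu=0$ and $F^{\prime}=F$. The product of all roots is $\e^{iK}$, so $n=2m$ is even and
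\begin{equation*}
ab=(-1)^{m-1}\e^{iK}\ ,\qquad\sigma(b)=\sigma(a)-mU\ .
\end{equation*}
Write $a=\rho\,\e^{i\theta}$ and $b=\rho^{-1}\e^{i\theta^{\prime}}$. The second equation says that $\sin\theta=\sin\theta^{\prime}$ and $(\rho-\rho^{-1})(\cos\theta+\cos\theta^{\prime})=mU\neq0$. Thus $\theta^{\prime}=\theta$ and $b=1/\bar{a}$. Moreover (\ref{def.a}) holds with $k=K$, so $K\in I_{n}$ and $ab\neq-1$.

Let $E$ be the energy of $u$. By (\ref{odd}) and (\ref{even}), the following identities hold on $F$:
\begin{equation*}
T_{1}T_{n}=ab\ ,\qquad\sigma(T_{1})-\sigma(T_{n})=mU\ ,\qquad T_{1}+T_{1}^{-1}+T_{n}+T_{n}^{-1}=E\ .
\end{equation*}
They give $2(1+(ab)^{-1})T_{1}=E+mU$. So $T_{1}F=aF$ and $T_{n}F=bF$. In each pair $(x_{2l},x_{2l+1})$ the function $F$ is antisymmetric, and both $\sigma(T_{2l})$ and $\sigma(T_{2l+1})$ act on it as $\sigma(a)-lU$. This determines its dependence on the pair to be $(-1)^{x_{2l}}q_{l}(x_{2l+1}-x_{2l})$. By (\ref{odd}) its spin part is $\mathsf{s}^{\otimes m}$. So $F$ is a multiple of (\ref{string}).\epf

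\section{Asymptotic Completeness and the Value of $N_{\mathrm{pp}}[N,K]$}\label{sec.main}

Throughout this section $N\geq2$ and $(N,K)\neq(2,\pi)$. We first note that, in each channel and for $i\neq j$,
\begin{equation}
v_{i}\neq v_{j}\qquad\text{almost everywhere on }\mathbb{T}_{\alpha}\ . \label{velocities}
\end{equation}
All $E_{n}^{\prime}$ are real-analytic and non-constant, which settles the case $r\geq3$. For $r=2$ we must exclude that $E_{n_{1}}(k)+E_{n_{2}}(K-k)$ is constant. For $n_{1}=n_{2}=1$ this happens only if $K=\pi$. Let $n_{1}$, say, be even. A constant sum would make $E_{n_{1}}$ an entire function. This is clear if $n_{2}=1$; if $n_{2}$ is even, the constant is nonzero and we square the identity. But $E_{n_{1}}^{2}$ has simple complex zeros, by (\ref{energy}).

\begin{lemma}[Wave Operators]\label{waveop}
The limits (\ref{def.Omega}) exist and are partial isometries with initial spaces $\cK_{\alpha}^{\pm}$. For a fixed sign, the ranges belonging to different channels are orthogonal.
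\end{lemma}

\pf For $r=1$, $J_{\alpha}$ is the embedding of the bound state, if there is one. Let $r\geq2$. By (\ref{velocities}), it suffices to consider smooth, compactly supported $\phi$ on whose support the $v_{i}$ are distinct and in a fixed order. Let $\Phi_{t}$ be the integral (\ref{def.J}) for $\e^{-itE_{\alpha}}\phi$, now taken for all positions of the blocks. It solves the Schr\"odinger equation without interaction between the blocks, and it has norm $\|\phi\|$.

By Lemma~\ref{strings} and non-stationary phase, there is an $\varepsilon>0$ such that $\Phi_{t}$ has norm $\mathcal{O}(|t|^{-\infty})$ outside the following region: the internal gaps are at most $\varepsilon|t|$, the blocks are at least $\varepsilon|t|$ apart, and they are arranged in the order of the numbers $tv_{i}$. If this is the order of the chamber, Cook's argument gives the limit, and its norm is $\|\phi\|$. Otherwise $J_{\alpha}\e^{-itE_{\alpha}}\phi\to0$.

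By density, for every $\phi\in\cK_{\alpha}$ the norm of $\Phi_{t}$ on a set where a gap between two blocks is bounded tends to zero. The distribution of the internal gaps in $\Phi_{t}$ does not depend on $t$. Two different channels have a gap that is internal for only one of them, so their ranges are orthogonal.\epf

The algebra $\cA_{N}$ acts on $\cH_{N}(K)$ as a countably generated commutative $\ast$-algebra of bounded operators. Fix $\psi\in\cH_{N}(K)$, and let $\mu$ be its joint spectral measure, a finite measure on the set of characters $\xi$. The cyclic subspace of $\psi$ is $L^{2}(\mu)$, and evaluation at a point is a bounded functional on it. So there is a Borel family of wave functions $u_{\xi}$ such that
\begin{equation}
[\chi(\tau)\psi](x)=\int\chi(\xi)\,u_{\xi}(x)\,\dd\mu(\xi) \label{expansion}
\end{equation}
for all bounded Borel functions $\chi$. Since the $\tau_{m}$ are local, $u_{\xi}\in\cE_{(N)}(\xi)$ for almost every $\xi$. For each finite linear combination $\ell$ of point evaluations, Bessel's inequality gives
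\begin{equation}
\int|\ell(u_{\xi})|^{2}\,\dd\mu(\xi)\ \leq\ \|\ell\|^{2}\ . \label{Bessel}
\end{equation}

For any composition $\alpha$, let $X_{i}$ be the last coordinate of its $i$-th block. We say that $(\beta,k^{\prime})$ \textit{refines} $(\alpha,k)$ if $\beta$ refines $\alpha$ and each $k_{i}$ is the sum of the corresponding components of $k^{\prime}$.

\begin{lemma}[Structure of the Generalized Eigenfunctions]\label{structure}
For almost every $\xi$, the function $u_{\xi}$ is, on the chamber and in a unique way, a finite sum of terms
\begin{equation}
u_{\xi,\alpha,k}(x)=\e^{i(k_{1}X_{1}+\dots+k_{r}X_{r})}\,\vartheta_{\xi,\alpha,k}\ . \label{terms}
\end{equation}
Here $\alpha$ is a composition, $k\in\mathbb{T}_{\alpha}$, and $\vartheta_{\xi,\alpha,k}$ is an exponentially decaying function of the internal gaps of $\alpha$. Call a nonzero term \emph{leading} if the terms of all its proper refinements vanish.
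\begin{enumerate}
\item[(i)] Let $\xi\mapsto k(\xi)\in\mathbb{T}_{\alpha}$ be a Borel map on a set $B$, with $u_{\xi,\alpha,k(\xi)}$ leading for all $\xi\in B$. Then the image of $\mu|_{B}$ under this map is absolutely continuous with respect to $\dd k$.
\item[(ii)] For almost every $\xi$ and each leading term, $\alpha$ is a channel, the term is $\varphi_{\alpha,k}$ times a spin vector, and the value of $H_{N}$ at $\xi$ is $E_{\alpha}(k)$.
\end{enumerate}
\end{lemma}

\pf Fix all gaps but one, and consider the Ces\`aro means of $|u_{\xi}|^{2}$ in the remaining gap. By (\ref{Bessel}) and Fatou's lemma, their lower limit is finite for almost every $\xi$. This excludes the terms (\ref{exp.poly}) with $|w|<1$, and those with $|w|=1$ and $\nu>0$. So, in each gap, $u_{\xi}$ lies in the direct sum of a finite-dimensional space of exponentially decaying sequences and a finite-dimensional space spanned by sequences $w^{-g}$ with $|w|=1$. Expanding the tensor product of these direct sums gives (\ref{terms}). The cuts of $\alpha$ are the gaps in which the term oscillates. Everything can be enumerated in a Borel way: the numbers $w$ are, up to sign, products of roots of $P$, and the terms are obtained from $u_{\xi}$ by Ces\`aro limits.

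(i) Fix a spin component, the internal gaps of $\alpha$, and $x_{N}=0$. As a function of the vector $h\in\mathbb{N}_{0}^{r-1}$ of gaps between the blocks, $u_{\xi}$ has the form
\begin{equation*}
\sum_{k}c_{\xi}(k)\,\e^{-i\langle\hat{k},h\rangle}+(\text{bounded terms that decay in some }h_{i})\ ,
\end{equation*}
where $\hat{k}_{i}\doteq k_{1}+\dots+k_{i}$. Up to a phase, $c_{\xi}(k)$ is the value of the sum of all terms refining $(\alpha,k)$. Let $\gamma$ be finitely supported on $\mathbb{N}_{0}^{r-1}$, and put $\hat{\gamma}(k)\doteq\sum_{h}\gamma(h)\e^{-i\langle\hat{k},h\rangle}$. Apply (\ref{Bessel}) to $\sum_{h^{\prime}}\gamma(h^{\prime})u_{\xi}(h+h^{\prime})$, average over $h\in[L,2L)^{r-1}$, and let $L\to\infty$. Fatou's lemma yields
\begin{equation*}
\int\sum_{k}|\hat{\gamma}(k)|^{2}\,|c_{\xi}(k)|^{2}\,\dd\mu(\xi)\ \leq\ \mathrm{const}\int_{\mathbb{T}_{\alpha}}|\hat{\gamma}(k)|^{2}\,\dd k\ .
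\end{equation*}
Every non-negative continuous function is a uniform limit of functions $|\hat{\gamma}|^{2}$. So the measure $\int\sum_{k}|c_{\xi}(k)|^{2}\delta_{k}\,\dd\mu(\xi)$ is bounded by a multiple of $\dd k$. For a leading term, $c_{\xi}(k)\neq0$ for one of the countably many choices made at the start. This proves (i).

(ii) The sum of all terms refining $(\alpha,k)$ is the component of the constant term $(u_{\xi})_{\alpha}$ on which the block translations equal $\e^{ik_{i}}$. A leading term therefore belongs to
\begin{equation*}
\cE_{\alpha}(\xi)\cap\big(\cH_{n_{1}}(k_{1})\otimes\dots\otimes\cH_{n_{r}}(k_{r})\big)\ .
\end{equation*}
This space is finite-dimensional and invariant under the $\ast$-algebra $\cA_{\alpha}$. It is thus spanned by tensor products of joint eigenvectors of the algebras $\cA_{n_{i}}$. The case $(n_{i},k_{i})=(2,\pi)$ is excluded by assumption if $r=1$. If $r\geq2$ it concerns only a $\mu$-null set, by (i). Now apply Theorem~\ref{th.bound} to each block, and note that the energy is additive by (\ref{tau1}).\epf

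We can now prove the main result.

\begin{theorem}[Asymptotic Completeness for All $N$ and $U$]\label{th.main}
Let $U\neq0$, $N\geq2$ and $K\in\Gamma^{\ast}$, with $(N,K)\neq(2,\pi)$. Then
\begin{equation*}
\Omega^{\pm}\doteq\bigoplus_{\alpha}\Omega_{\alpha}^{\pm}:\ \bigoplus_{\alpha}\cK_{\alpha}^{\pm}\to\cH_{N}(K)
\end{equation*}
is unitary, and $H_{N}(K)\,\Omega_{\alpha}^{\pm}=\Omega_{\alpha}^{\pm}E_{\alpha}$. The operator $H_{N}(K)$ has no singular continuous spectrum. If $N$ is even and $K\in I_{N}$, its only eigenvalue is $E_{N}(K)$, which is simple, with eigenvector $\varphi_{N,K}$. In all other cases it has no eigenvalue.
\end{theorem}

\pf By Lemma~\ref{waveop}, $\Omega^{\pm}$ is an isometry, and the intertwining relation follows from (\ref{def.Omega}). We show that any $\psi\in\cH_{N}(K)$ lies in its range.

To each nonzero term $u_{\xi,\alpha,k}$ assign, in a Borel way, a leading refinement $(\beta,k^{\prime})$. If the term is itself leading, then $(\beta,k^{\prime})=(\alpha,k)$. Up to a $\mu$-null set, the set of characters is a countable disjoint union of Borel sets $B$ with the following properties:
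\begin{itemize}
\item On $B$ the nonzero terms are enumerated by a fixed finite list, and $\alpha$ and $\beta$ are constant for each entry of the list.
\item For each entry, the $\ell^{2}$-norm of $\vartheta_{\xi,\alpha,k(\xi)}$ is bounded on $B$.
\item For each entry, the image of $\mu|_{B}$ under $\xi\mapsto k^{\prime}(\xi)$ has a bounded density on $\mathbb{T}_{\beta}$.
\end{itemize}
The last property is obtained from Lemma~\ref{structure}(i), by subdividing according to the size of the density. The range of $\Omega^{\pm}$ is closed, so it suffices to treat $\psi_{B}\doteq\mathbf{1}_{B}(\tau)\psi$.

Insert (\ref{terms}) in (\ref{expansion}) and use Lemma~\ref{structure}(ii). On the chamber, $\e^{-itH_{N}(K)}\psi_{B}$ is then a finite sum of expressions
\begin{equation}
\int_{\mathbb{T}_{\beta}}\e^{-itE_{\beta}(k^{\prime})}\,\e^{i(k_{1}X_{1}+\dots+k_{r}X_{r})}\,\vartheta(k^{\prime})\,\dd k^{\prime}\ . \label{piece}
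\end{equation}
Here $\beta$ is a channel, and $k=k(k^{\prime})\in\mathbb{T}_{\alpha}$ is the vector of block sums of $k^{\prime}$. The density $\vartheta$ is a bounded function of $k^{\prime}$ with values in the square-summable functions of the internal gaps of $\alpha$.

Suppose that $\beta\neq\alpha$. By Plancherel's identity in the block positions, the squared norm of (\ref{piece}) is at most a constant times
\begin{equation*}
\int_{\mathbb{T}_{\alpha}}\Big\|\int_{\{k^{\prime}\,|\,k(k^{\prime})=k\}}\e^{-itE_{\beta}(k^{\prime})}\,\vartheta(k^{\prime})\,\dd k^{\prime}\Big\|^{2}\,\dd k\ .
\end{equation*}
The inner integral runs over a torus of positive dimension. By (\ref{velocities}), the gradient of $E_{\beta}$ along these tori is nonzero almost everywhere. So, for almost every $k$, the inner integral tends to zero as $|t|\to\infty$, by the Riemann--Lebesgue lemma. By dominated convergence, (\ref{piece}) tends to zero in norm.

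Suppose that $\beta=\alpha$. By Lemma~\ref{structure}(ii), (\ref{piece}) is the integral (\ref{def.J}) for $\e^{-itE_{\alpha}}\phi$, with some $\phi\in\cK_{\alpha}$. It differs from $J_{\alpha}\e^{-itE_{\alpha}}\phi$ only where a gap between blocks vanishes. That part tends to zero, by the proof of Lemma~\ref{waveop}.

We have found $\phi_{\alpha}\in\cK_{\alpha}$ with
\begin{equation*}
\lim_{|t|\to\infty}\Big\|\e^{-itH_{N}(K)}\psi_{B}-\sum_{\alpha}J_{\alpha}\e^{-itE_{\alpha}}\phi_{\alpha}\Big\|=0\ .
\end{equation*}
Hence $\psi_{B}=\sum_{\alpha}\Omega_{\alpha}^{\pm}\phi_{\alpha}$, and $\Omega^{\pm}$ is unitary.

By (\ref{velocities}), multiplication by $E_{\alpha}$ has purely absolutely continuous spectrum in each channel with $r\geq2$. The space $\cK_{(N)}$ is present and nonzero exactly when $N$ is even and $K\in I_{N}$, and it is then one-dimensional. This gives the remaining claims.\epf

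Integrating over $K$, and using that each $E_{n}^{\prime}$ has only finitely many zeros, we obtain the corresponding statement in the full $N$-electron space.

\begin{corollary}
For all $N\geq1$ and $U\neq0$, the operator $H_{N}$ on $\bigwedge^{N}\ell^{2}(\Gamma;\C^{2})$ has purely absolutely continuous spectrum. As $t\to\pm\infty$, each orbit $\e^{-itH_{N}}\psi$ is asymptotic in norm to a superposition of freely moving electrons and strings (\ref{string}).
\end{corollary}

\section{Appendix}\label{Appendix}

\subsection{Proof of Lemma \ref{compact}}\label{proof.compact}

Let $d$ be the largest diameter $x_{n}-x_{1}$ on the support of $u$. Let $c$ be a configuration of diameter $d$ with $u(c)\neq0$. Move a rightmost electron one step to the right, and evaluate $H_{n}u=Eu$ at the resulting configuration, using (\ref{H.conf}). Apart from $c$, this configuration has at most one neighbor $c^{\prime}$ of diameter $d$. It is obtained by moving the leftmost electron to the right, and it exists only if that electron is alone on its site and free to move. Since $u(c)\neq0$, it must exist, and $u(c^{\prime})=-u(c)$.

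For $n=2$, $c^{\prime}$ is the translate of $c$ by one step, so $\zeta=-1$. For $n\geq3$ we iterate, always moving the same two electrons. The other $n-2$ stay in place. After finitely many steps the leftmost electron shares its site or is blocked, a contradiction.\epf

\subsection{Proof of Lemmas \ref{Bethe} and \ref{strings}}\label{proof.Bethe}

Condition $(\mathbf{W}_{j})$ says that $(1-\Pi_{j})F$ and $(U-D_{j})\Pi_{j}F$ are antisymmetric in $x_{j},x_{j+1}$. In particular, they vanish for $x_{j}=x_{j+1}$. The first of these facts shows that $\widetilde{F}$ exists. The function $F_{0}\doteq\sum_{j}(T_{j}+T_{j}^{-1})F$ satisfies the wall conditions too. So $H_{n}\widetilde{F}$ and $F_{0}$ both vanish at points of the chamber with three equal coordinates.

At any other point of the chamber, each pair $x_{j}=x_{j+1}$ gives two moves that leave the chamber. Reordering them, we see that this pair contributes
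\begin{equation*}
(2\Pi_{j}-1)\big(T_{j+1}+T_{j}^{-1}\big)F-\big(T_{j}+T_{j+1}^{-1}\big)F+UF
\end{equation*}
to $H_{n}\widetilde{F}-F_{0}$. The singlet part of this expression is $(U-D_{j})\Pi_{j}F$. Its triplet part is $(U-T_{j}-T_{j}^{-1}-T_{j+1}-T_{j+1}^{-1})(1-\Pi_{j})F$. Both vanish for $x_{j}=x_{j+1}$. This proves Lemma~\ref{Bethe}.

Let $F$ be the right side of (\ref{string}), regarded as a function on $\Gamma^{2m}$. By (\ref{def.a}), $\sigma(1/\bar{a})=\sigma(a)-mU$. With $q_{l}(-g)=-(-1)^{g}q_{l}(g)$, one checks that $F$ satisfies (\ref{odd}) and (\ref{even}), and hence all $(\mathbf{W}_{j})$. By (\ref{even}), the inner pairs do not contribute to the energy, and each contributes a factor $-1$ to $T$. So $T\widetilde{F}=\e^{ik}\widetilde{F}$, and the energy is
\begin{equation*}
a+a^{-1}+\bar{a}+\bar{a}^{-1}=2(\rho+\rho^{-1})\cos\theta=E_{2m}(k)\ .
\end{equation*}
The map $\sigma$ sends the circles $|z|=\rho^{\prime}\geq1$ to nested ellipses. For $0<l<m$, the point $\sigma(a)-lU$ lies in the interior of a chord of the ellipse with $\rho^{\prime}=\rho$. Hence $|q_{l}(g)|\leq g\rho_{l}^{g}$ for $g\geq0$, with some $\rho_{l}<\rho$. At $x_{2m}=0$ we have $|a^{x_{1}}|=\rho^{-\sum g_{j}}$, which gives exponential decay. These bounds persist in a complex neighborhood of $k$, and Cauchy's estimates control the derivatives. This proves Lemma~\ref{strings}.\epf

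\subsection{Proof of Lemma \ref{wall}}\label{proof.wall}

The variables outside the block are parameters, so we write $j=1$. Put $T=T_{1}T_{2}$, $Z\doteq T_{1}+T_{2}$ and $\delta\doteq\delta_{x_{1},x_{2}}$. The Hamiltonian of the block is $H=(1+T^{-1})Z+U\delta$. Let $\cG\subset\cE_{\alpha}(\xi)$ be the generalized eigenspace containing $f$. We claim that there is an operator $\mathsf{Z}:\cG\to\cG$ such that
\begin{equation}
\mathsf{Z}f^{\prime}=Zf^{\prime}\quad\text{for }x_{1}\neq x_{2}\text{ and all }f^{\prime}\in\cG\ . \label{Z}
\end{equation}
If the eigenvalue of $T$ on $\cG$ is not $-1$, take $\mathsf{Z}=(1+T^{-1})^{-1}H$.

Otherwise, $1-T^{-1}$ and $H-U$ are invertible on $\cG$, since the character is not $\eta$. By (\ref{Lambda}), twice the coefficient of $\lambda^{2}$ in $\log(\Lambda(\lambda,z)/z)$ is $z^{2}-z^{-2}-U\sigma(z)$. Let $Q\in\cA_{2}$ be twice the coefficient of $\lambda^{2}$ in $\log(T^{-1}\tau)$, plus $2(T-T^{-1})$. Lemma~\ref{relations}(ii) gives
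\begin{equation*}
(1+T^{-1})\,Q=(1-T^{-1})\,H(H-U)\ .
\end{equation*}
On the other hand, $Y\doteq Z(H-U)+U\delta Z$ satisfies $(1+T^{-1})Y=H(H-U)$. A local operator annihilated by $1+T^{-1}$ is zero, so $Q=(1-T^{-1})Y$. Hence $Y$ preserves $\cG$, and $\mathsf{Z}\doteq Y(H-U)^{-1}$ satisfies (\ref{Z}).

By (\ref{Z}), $(\mathsf{Z}f^{\prime})_{\beta}=Zf_{\beta}^{\prime}$. Suppose that $f^{\prime}\neq f_{\beta}^{\prime}$ somewhere in $\{x_{1}\leq x_{2}\}$, for some $f^{\prime}\in\cG$. Choose $f^{\prime}$ so that the largest gap $d\geq0$ at which this happens is maximal. At gap $d+1$ we have
\begin{equation*}
\big[\mathsf{Z}f^{\prime}-(\mathsf{Z}f^{\prime})_{\beta}\big](x,x+d+1)=\big[f^{\prime}-f_{\beta}^{\prime}\big](x+1,x+d+1)\ ,
\end{equation*}
which contradicts maximality. So $f^{\prime}=f_{\beta}^{\prime}$ on $\{x_{1}\leq x_{2}\}$ for all $f^{\prime}\in\cG$.

Put $F\doteq f_{\beta}$. On the diagonal, $(1-\Pi_{1})F=0$ by antisymmetry of $f$. The function $\Pi_{1}f$ is symmetric in $x_{1},x_{2}$, so on the diagonal $\Pi_{1}Hf=[2(1+T^{-1})T_{2}+U]\Pi_{1}F$. This must equal $\Pi_{1}(Hf)_{\beta}=(1+T^{-1})Z\Pi_{1}F$. Together these facts say that $G\doteq(U-D_{1}\Pi_{1})F$ vanishes on the diagonal.

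We may replace $f$ by any polynomial in $T^{\pm1}$ and $\mathsf{Z}$ applied to $f$. Thus $p(T_{1},T_{2})G$ vanishes at $(0,0)$ for each symmetric Laurent polynomial $p$. Taking $p=T_{1}^{x_{1}}T_{2}^{x_{2}}+T_{1}^{x_{2}}T_{2}^{x_{1}}$ gives $(1+s_{1})G=0$.\epf

\subsection{Proof of Lemma \ref{eta}}\label{proof.eta}

On $\cE_{(1,2)}(\xi)$ the only eigenvalue of $T_{1}$ is $z$, and the transfer matrix of the pair is $\xi\,\Lambda(\lambda,T_{1})^{-1}$. We first show that $T_{1}=z$ on this space. If not, there is an invariant plane on which $T_{1}=z+\epsilon$ with $\epsilon\neq0=\epsilon^{2}$. The pair then defines a homomorphism $\cA_{2}\to\C[\epsilon]/(\epsilon^{2})$. Consider the linear system (\ref{Baxter}) for the pair, over this ring. Its minors of size three vanish, by the proof of Lemma~\ref{characters}, and it has rank two at $\epsilon=0$. So it has a solution $P_{\epsilon}=y+\mathcal{O}(\epsilon)$. Then $(y-z-\epsilon)P_{\epsilon}$ solves (\ref{Baxter}) for $\xi$, and is a multiple of $y(y-z)$ by uniqueness. Evaluating at $y=z$ gives $\epsilon z=0$, a contradiction.

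Hence the pair in $f_{(1,2)}$ is a true eigenfunction for $\eta$. It follows that
\begin{equation}
f=0\qquad\text{if }g_{1}>g_{\ast}\text{ and }g_{2}\geq1\ . \label{onsite}
\end{equation}
Assume that $f\neq0$. Since $f_{(2,1)}=0$, there is a largest value $d$ of $g_{2}$ on the support of $f$. We evaluate the eigenvalue equation, in the form (\ref{H.conf}), at configurations with $g_{2}=d+1$. Those with $g_{1}\geq1$ show that, for fixed spins and $x_{1}<x_{2}$,
\begin{equation}
f(x_{1},x_{2}+1,x_{2}+1+d)=-f(x_{1},x_{2},x_{2}+d)\ . \label{alternate}
\end{equation}

Let $d\geq1$. By (\ref{onsite}) and (\ref{alternate}), $f$ vanishes for $g_{2}=d$ and $g_{1}\geq1$. The equation at $g_{1}=0$, $g_{2}=d+1$ expresses the values at $g_{1}=0$, $g_{2}=d$ through those at $g_{1}=1$, $g_{2}=d$. So they vanish too, contrary to the choice of $d$.

Let $d=0$. Consider a doubly occupied site $x$ with a single electron at $x+1$. The only neighbor of this configuration with $g_{2}=0$ has the single electron at $x$ and the doubly occupied site at $x+1$. So $f$ vanishes for $g_{1}=1$, $g_{2}=0$. By (\ref{alternate}), $f=0$, again a contradiction.\epf

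\end{document}
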